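\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{secondthm}{Second Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
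\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title{Ample Tangent Sheaves in Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorems of Mori and Sieder to normal varieties over any algebraically closed field: a normal projective variety has ample tangent sheaf if and only if it is a projective space, or a quadric of rank three in characteristic two. Over $\CC$ we also classify all ample subsheaves of tangent sheaves of normal projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is the following classification.

\begin{mainthm}
Let $X$ be a normal projective variety of dimension $n\geq1$ over an algebraically closed field $k$. The tangent sheaf $\cT_X$ is ample if and only if
\begin{enumerate}
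\item $X\simeq\PP^n$, or
\item $\chr k=2$, $n\geq2$ and $X\simeq\{x_0x_1=x_2^2\}\subset\PP^{n+1}$.
\end{enumerate}
\end{mainthm}

Nothing beyond normality is asked of the singularities. In particular $\cT_X$ is not assumed locally free, and $K_X$ is not assumed $\QQ$-Cartier. Two cases were known.

\begin{thm*}[\cite{Mor79}, \cite{Sie17}]
Let $X$ be a normal projective variety with ample tangent sheaf. If $X$ is smooth, or if $k=\CC$, then $X$ is a projective space.
\end{thm*}

Over $\CC$ we strengthen Sieder's theorem in another direction, by asking only for an ample subsheaf.

\begin{secondthm}
Let $X$ be a normal complex projective variety of dimension $n$ and $\cE\subset\cT_X$ an ample coherent subsheaf of rank $r\geq1$. Then either $(X,\cE)\simeq(\PP^n,\cT_{\PP^n})$, or $X$ is a generalised cone with vertex $\PP^{r-1}$ and $\cE\simeq\cO_X(1)^{\oplus r}$.
\end{secondthm}

Normality cannot be dropped from the Main Theorem: the tangent sheaf of the complex cuspidal cubic is the direct image of $\cO_{\PP^1}(1)$, which is ample. The Second Theorem does not extend to all characteristics, as smooth quadrics of odd dimension at least three in characteristic two show \cite{Wah83}.

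For complex manifolds the Second Theorem is due to Andreatta and Wi\'sniewski \cite{AW01} if $\cE$ is locally free, and to Liu \cite{Liu19} in general. For exterior powers on manifolds see \cite{ADK08,Gho26}. On normal complex varieties, Wahl \cite{Wah83} settled the case of a line bundle $\cE$. Araujo and Druel \cite{AD14} and H\"oring \cite{Hor14} characterised generalised cones by foliations of maximal index, and strictly nef tangent sheaves are treated in \cite[Proposition 7.5]{IMZ23}. Fujino, Jovinelly, Lehmann and Riedl \cite{FJLR26} characterise $\PP^n$ among complex log canonical varieties by an extremal ray of length greater than $n$. In positive characteristic, Ballico \cite{Bal93} studied singular varieties whose tangent sheaf is ample and locally free. The freeness of the tangent sheaf of $xy=z^p$ in characteristic $p$, which accounts for case (2), is classical \cite{Lip65}. What we prove is that there is no other exception.

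\subsubsection*{Outline of the proofs}

Sieder lifts vector fields to a resolution. In positive characteristic resolutions are not known to exist, and vector fields need not lift even for surfaces. We are therefore left without a deformation theory for rational curves that meet $\Sing X$.

As a substitute, we degenerate a curve in the smooth locus into a long chain of rational curves and count the parameters of its nodes (Lemma \ref{lem:chain}). This is a form of Mori's bend-and-break. It is inspired by the breaking at many points in \cite{JLR25}; incidence conditions with general divisors are also used in \cite{FJLR26}, and large families of rational curves are the subject of \cite{JLR26}. The count gives a family of rational curves through a smooth point, either of dimension $n-1$, or of dimension $n-2$ and of least possible degree (Proposition \ref{prop:families}). Its general member avoids the singularities of codimension at least three, so that resolution of surfaces is all we need. In the first case a variant of Mori's argument gives $\PP^n$. In the second case $X$ is covered by rational curves of degree $n$ through a double point, and we identify it with a quadric.

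For the Second Theorem we follow the strategy of \cite{AD13,Liu19} and find a point common to all leaves of $\cE$. We do this on a modification where $\cE$ becomes locally free. This forces $\cE$ to split, and Wahl's method then yields the cone.

\section{Preliminaries}

Varieties are integral and defined over an algebraically closed field $k$. We write $X_\reg$ for the smooth locus and $\cT_X=\mathcal{H}om(\Omega^1_X,\cO_X)$.

\begin{defn}[ample sheaf]
A coherent sheaf $\cE$ on a projective variety is \emph{ample} if, for each coherent sheaf $\cF$, the sheaf $S^a\cE\otimes\cF$ is globally generated for all $a\gg0$.
\end{defn}

Quotients and finite pull-backs of ample sheaves are ample.

Let $\cE$ be a torsion-free sheaf of rank $r$ on a normal projective variety $X$. The Grassmannian of rank $r$ quotients of $\cE$ has a unique component dominating $X$. We call its normalisation $\pi\colon Y\to X$ the \emph{modification associated with $\cE$}. It is an isomorphism over the locus where $\cE$ is locally free. It carries a locally free quotient $\pi^*\cE\to E$ of rank $r$, and $\det E$ is $\pi$-ample.

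\begin{lem}\label{lem:det}
If $\cE$ is ample, then $\det E$ is ample. Its degree is at least $r$ on every rational curve not contracted by $\pi$.
\end{lem}

\begin{proof}
Let $H$ be ample on $X$. For $a\gg0$ the bundle $S^aE\otimes\pi^*H^{-1}$ is globally generated, so $\frac ar\det E-\pi^*H$ is nef. Since $\det E+b\pi^*H$ is ample for $b\gg0$, so is $\det E$. On the normalisation of a rational curve not contracted by $\pi$, the bundle $E$ is ample, hence a sum of $r$ line bundles of positive degree.
\end{proof}

We use the standard estimate \cite[II.1.2, II.1.7]{Kol96}: for a map $f$ from a smooth projective curve $\Gamma$ of genus $g$ to a smooth $n$-fold $X'$,
\begin{equation}\label{eq:def}
\dim_{[f]}\Mor(\Gamma,X')\geq-\deg f^*K_{X'}+n(1-g).
\end{equation}
Fixing the image of one point lowers the bound by $n$.

For a point $x$ of a projective variety $X$, let $\cR_x$ be the space of maps $(\PP^1,0)\to(X,x)$ that are birational onto their image, modulo $\Aut(\PP^1,0)$; compare \cite[II.2]{Kol96}. Such maps have trivial automorphism group schemes. Thus $\cR_x$ carries a universal family, and it is open in the space of one-pointed stable maps of genus zero sending the marked point to $x$. The latter space is projective in each degree, in any characteristic \cite{AO01}.

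\begin{defn}[family through a point]
A \emph{family through $x$} is the normalisation $V$ of an irreducible closed subvariety of $\cR_x$. It comes with a $\PP^1$-bundle $q\colon U\to V$, a map $e\colon U\to X$ and a section $\sigma\subset U$ with $e(\sigma)=x$. We identify $\sigma$ with $V$ and put
\[
A=\cO_U(-\sigma)|_\sigma,\qquad L=\cO_U(\sigma)\otimes q^*A.
\]
The family is \emph{complete} if $V$ is projective. In that case $U\xrightarrow{c}\bar U\xrightarrow{\bar e}X$ denotes the Stein factorisation of $e$.
\end{defn}

\begin{lem}\label{lem:cone}
Let $V$ be a complete family through $x$, of dimension $v$.
\begin{enumerate}
\item A line bundle on $X$ of degree $h$ on the members of $V$ pulls back to $L^h$.
\item $A$ is ample. The map $c$ contracts $\sigma$ to a point $o$ and is an isomorphism elsewhere.
\item If $Z\subset X$ is closed and $x\notin Z$, the members meeting $Z$ form a closed subset of $V$ of dimension at most $\dim Z$.
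\item Every $\mathfrak m_o$-primary ideal $I$ has multiplicity $\mult I\geq A^v$. If equality holds, then $I\cO_U=\cO_U(-\sigma)$.
\item If $H^1(V,A)=0$, then $\bar U\simeq\Proj\bigl(\bigoplus_{j\geq0}H^0(V,A^j)\bigr)[t]$ with $\deg t=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Both bundles are trivial on $\sigma$ and have degree $h$ on the fibres.

(2) For a subvariety $B\subset V$ of dimension $b$ we have $L^{b+1}\cdot q^{-1}B=A^b\cdot B$. Only finitely many members have a given image. So if $B$ is a curve, then $e(q^{-1}B)$ is a surface, and $A\cdot B>0$ by (1). Hence $L$ is positive on every curve not contained in $\sigma$, which gives the claim on $c$. It follows that $A^b\cdot B>0$ for every $B$, and $A$ is ample by Nakai's criterion.

(3) By (2), the map $e^{-1}(Z)\to Z$ is finite.

(4) As $-\sigma$ is $c$-ample, the ideal $J=c_*\cO_U(-a\sigma)$ generates $\cO_U(-a\sigma)$ for $a\gg0$. Thus $\mult J=a^{v+1}A^v$, and the inequality follows from $I^a\subset J$. In case of equality, $I^a$ and $J$ have the same integral closure by Rees' theorem \cite{Ree61}. Write $I\cO_U=I'\cdot\cO_U(-\sigma)$. Then the integral closure of $(I')^a$ is $\cO_U$, so $I'=\cO_U$.

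(5) The sequence $0\to A\to q_*L\to\cO_V\to0$ splits, and $\bar U=\Proj\bigoplus_j H^0(U,L^j)$.
\end{proof}

The next lemma enters both theorems. It is a version for sheaves of an argument on uniform bundles from \cite{AW01}. The descent step is familiar from the theory of essentially finite bundles \cite{BdS11}.

\begin{lem}\label{lem:split}
Let $\cE$ be an ample torsion-free sheaf of rank $r$ on a normal projective $n$-fold $X$, with associated modification $\pi\colon Y\to X$. Let $V$ be a family through a point of $Y$ with $\dim V\geq n-1$, whose members are not contracted by $\pi$ and have degree $r$ with respect to $\det E$. Then $V$ is complete of dimension $n-1$, the map $\pi$ is an isomorphism, and $\cE$ is locally free.

If moreover $\chr k=0$ or $\cE=\cT_X$, then on some connected finite \'etale Galois cover $X_1\to X$ the sheaf $\cE$ becomes $N^{\oplus r}$ for an ample line bundle $N$.
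\end{lem}

\begin{proof}
A stable limit of members of $V$ has a component that is not contracted in $X$. By Lemma \ref{lem:det} this component maps birationally onto its image, and all other components are contracted in $Y$. A contracted end of the tree would have at most two special points, so there are no other components. Thus $V$ is complete. By Lemma \ref{lem:cone}, $\dim V=n-1$, the map $e\colon U\to Y$ is surjective, and $Y$ has Picard number one. Hence $\pi$ is finite, so it is an isomorphism and $\cE=E$.

On each member $\cE$ is $\cO(1)^{\oplus r}$. So $e^*\cE\otimes L^{-1}$ is trivial on the fibres of $q$ and on $\sigma$, hence trivial. Therefore $\cG=\mathcal{E}nd\,\cE$ becomes trivial on $\bar U$. Let $Z$ be the normalisation of $X$ in a finite normal extension of $k(X)$ containing $k(\bar U)$, and let $G=\Aut(Z/X)$. Let $G_0$ be the kernel of the action of $G$ on $H^0(Z,\cG_Z)$. Evaluation at any point is an isomorphism, so $G_0$ contains all stabilisers. Thus $Z/G_0\to Z/G$ is an \'etale Galois cover, and $\cG$ is trivial on $Z/G_0$. Since $Z/G\to X$ is purely inseparable, this cover is the pull-back of an \'etale Galois cover $X_1\to X$, and $Z/G_0\to X_1$ is purely inseparable.

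In characteristic zero $\cG$ is now trivial on $X_1$. In positive characteristic it becomes trivial after pulling back by a power of the Frobenius $F$ of $X_1$. If $\cE=\cT_X$, then $\cT_{X_1}$ is ample, so $(X_1)_\reg$ has no non-zero $1$-forms. Suppose that $\cG'$ is a bundle with $F^*\cG'$ trivial. All sections of $F^*\cG'$ are then horizontal for the canonical connection. By Cartier descent they come from $\cG'$ on the smooth locus, and by normality on all of $X_1$. So $\cG'$ is trivial. By induction $\cG$ is trivial on $X_1$.

In both cases the algebra of global endomorphisms of $\cE_{X_1}$ is the full matrix algebra of size $r$, which gives $\cE_{X_1}\simeq N^{\oplus r}$.
\end{proof}

\section{Projective varieties with ample tangent sheaves}

This section proves the following statement and deduces the Main Theorem from it.

\begin{thm}\label{thm:charp}
Let $X$ be a normal projective variety of dimension $n\geq2$ in characteristic $p>0$, with $\cT_X$ ample. Then $X\simeq\PP^n$, or $p=2$ and $X\simeq\{x_0x_1=x_2^2\}\subset\PP^{n+1}$.
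\end{thm}

Until its proof is complete, $X$ is as in the theorem. Hypothesis and conclusion are insensitive to extensions of the algebraically closed ground field.

\subsection*{Degrees of curves}

Let $C\subset X$ be a complete curve meeting $X_\reg$, with normalisation map $f$. For an integer $m>0$, to be fixed in the next lemma, put
\[
\delta(C)=\deg(f^*\cT_X/\text{torsion}),\qquad
\kappa(C)=\tfrac1m\deg(f^*\cO_X(-mK_X)/\text{torsion}).
\]
The natural map $(\bigwedge^n\cT_X)^{\otimes m}\to\cO_X(-mK_X)$ induces an inclusion of line bundles on the normalisation of $C$, so $\delta\leq\kappa$. Both numbers are intersection numbers on the associated modifications. In an irreducible family they therefore take the same values on the general member as on the geometric generic one. If $C$ is rational, then $\delta(C)\geq n$.

\begin{lem}\label{lem:codim2}
There are an integer $m>0$, an open set $X^\circ\supset X_\reg$ whose complement has codimension at least three, a projective birational map $\rho\colon X'\to X^\circ$ with $X'$ smooth, and an effective exceptional $\QQ$-divisor $\Delta$, with the following properties.
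\begin{enumerate}
\item $\rho$ is an isomorphism over $X_\reg$. The set $\Sing X^\circ$ has pure codimension two and its preimage has pure codimension one, unless both are empty. The divisor $K_{X'}+\Delta$ is numerically trivial on the fibres of $\rho$.
\item If $s\in\Sing X^\circ$ and $\rho^{-1}(s)\not\subset\Supp\Delta$, then $X$ has a hypersurface singularity of multiplicity two at $s$.
\item Let $C\subset X^\circ$ be a complete curve meeting $X_\reg$, with strict transform $C'$, and put $\mu(C)=-(K_{X'}+\Delta)\cdot C'$. Then $\delta(C)\leq\mu(C)$. If $\delta(C)=\kappa(C)$, then $\cT_X$ is locally free along $C$ and $\delta(C)=\mu(C)$.
\end{enumerate}
These properties persist under extension of the ground field.
\end{lem}

\begin{proof}
Let $R$ be the local ring of $X$ at a singular point of codimension two; there are finitely many such points. Let $Z\to\Spec R$ be the minimal resolution, so that $K_Z$ is relatively nef \cite[Theorem 2.25]{Kol13}. The exceptional curves form a connected, negative definite configuration. Hence an exceptional $\QQ$-divisor that is non-positive on all of them is either zero or effective with full support. This applies to the divisor $\Delta$ defined by $K_Z+\Delta\equiv0$.

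If $\Delta=0$, every effective exceptional cycle $\Theta\neq0$ has $\chi(\cO_\Theta)=-\Theta^2/2>0$. By Artin's criterion \cite[\S\S23, 27]{Lip69}, $R$ is then a rational singularity of multiplicity $-\Theta^2/\chi(\cO_\Theta)=2$, where $\Theta$ is the fundamental cycle. Its embedding dimension is three.

Let $J$ be the image of $\bigwedge^n\cT_R$ in the rational sections of $\omega_Z^{-1}$. Write
\[
J\cO_Z=\mathfrak a\cdot\cO_Z(D),\qquad D=-(K_Z+\Delta)-G,
\]
with $\mathfrak a$ an ideal of finite colength and $G$ an exceptional $\QQ$-divisor. Since $J$ generates $\cO_Z(D)$ outside finitely many points, $D$ is relatively nef. So $G$ is zero or effective with full support.

Suppose $G=0$. Choose $v_1\wedge\dots\wedge v_n\in J$ that does not vanish identically on some exceptional curve, as a section of $\cO_Z(D)$. Since $D\equiv0$ and the exceptional set is connected, this section vanishes nowhere. The $v_i$ are then a basis of $\cT_R$ on the punctured spectrum, hence everywhere. Conversely, if $\cT_R$ is free, then $J$ is principal, so $\mathfrak a=\cO_Z$ and $G=0$.

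Suppose $G\neq0$. Choose an exceptional $\QQ$-divisor $G'$ with $-G'$ relatively ample, so small that $G-G'$ is effective with full support. For $m$ large and divisible, $-m(K_Z+\Delta+G')$ is globally generated, and its sections are sections of $\cO_X(-mK_X)$ over $R$. Therefore
\begin{equation}\label{eq:strict}
J^m\cO_Z\subset\cO_Z(-m(G-G'))\cdot\bigl(\cO_X(-mK_X)\cO_Z\bigr).
\end{equation}

Choose one $m$ for all the rings $R$ and spread out the resolutions, divisors and inclusions above. After removing a closed subset of $\Sing X$ of codimension at least three in $X$, we obtain (1) and (2). Here $X'$ is smooth because it is regular and $k$ is perfect. For (3), we have $\delta(C)\leq D\cdot C'\leq\mu(C)$. If $C$ meets a component of $\Sing X^\circ$ with $G\neq0$, then \eqref{eq:strict} gives $\delta(C)<\kappa(C)$. Otherwise $\cT_X$ is locally free along $C$ and $\delta(C)=\mu(C)$. The spread-out data are compatible with extension of $k$.
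\end{proof}

We fix these data from now on.

\begin{lem}\label{lem:complete}
Let $V$ be a family through $x\in X_\reg$ whose general member has $\delta\leq n+1$. Then $V$ is complete. If $\dim V\geq n-1$, its general member lies in $X_\reg$.
\end{lem}

\begin{proof}
Lift a one-parameter degeneration of general members to the modification associated with $\cT_X$. Since $n+1<2n$, Lemma \ref{lem:det} shows that exactly one component of the limit is not contracted in $X$, and that it maps birationally onto its image in $X$. As in Lemma \ref{lem:split}, the stable limit in $X$ is irreducible. The second claim follows from Lemma \ref{lem:cone}(3).
\end{proof}

\begin{lem}\label{lem:meet}
Let $C\subset X^\circ$ be a rational curve meeting both $X_\reg$ and $\Sing X$. If $\mu(C)\leq n+1$, then $\mu(C)=-K_{X'}\cdot C'=n$, and $C'$ is disjoint from $\Delta$.
\end{lem}

\begin{proof}
We have $n\leq\delta(C)\leq\mu(C)\leq\mu(C)+\Delta\cdot C'=-K_{X'}\cdot C'$. Suppose the last number is at least $n+1$. By \eqref{eq:def}, the deformations of $C'$ fixing a point over $X_\reg$ give a family of dimension at least $n-1$ through a smooth point of $X$. Its general member has $\delta\leq\mu\leq n+1$. It also meets $\Sing X$, because $C'$ has positive intersection with an exceptional divisor. This contradicts Lemma \ref{lem:complete}.
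\end{proof}

\subsection*{Large families of rational curves}

The following lemma holds for arbitrary projective varieties. For a point $y$ with values in an extension of $k$, we write $k(y)$ for its field of definition.

\begin{lem}\label{lem:chain}
Let $\pi\colon Y\to X$ be a birational morphism of projective varieties and $\Gamma$ a smooth projective curve. Let $W\subset\Mor(\Gamma,Y)$ be a subvariety of dimension $\nu\geq1$, consisting of maps into the locus where $\pi$ is an isomorphism. Over some algebraically closed field $K\supset k$ there are rational curves $C_1,\dots,C_{\ell+j}\subset Y_K$, not contracted by $\pi$ and not necessarily distinct, and points $y_0,\dots,y_\ell\in X(K)$, such that
\begin{enumerate}
\item $y_{i-1},y_i\in\pi(C_i)$ for $1\leq i\leq\ell$;
\item $\sum_{i=1}^{\ell+j}M\cdot C_i\leq\deg f^*M$ for $f\in W$ and every nef $\QQ$-Cartier divisor $M$ on $Y$;
\item $\nu\leq\trdeg_k k(y_0,\dots,y_\ell)+\ell+j$.
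\end{enumerate}
\end{lem}

\begin{proof}
Embed $X$ in a projective space. Let $H_1,\dots,H_\nu$ be independent generic hyperplanes, let $a_1,\dots,a_\nu$ be further independent variables, and let $K$ be the algebraic closure of the field they generate. Fix a local parameter $z$ at a $k$-point of $\Gamma$. Let $p_i\in\Gamma(K[[t]])$ be the point centred there with $z(p_i)=a_it^i$. The $p_i$ and $H_i$ are independent and generic over $k$.

Over $\overline{K((t))}$ there is an $f\in W$ with $\pi f(p_i)\in H_i$ for all $i$. Indeed, suppose the first $i-1$ conditions define a set with a component of dimension at least $\nu-i+1>0$. As $p_i$ is generic over the field of definition of this component, the map $f\mapsto\pi f(p_i)$ is not constant on it. So $H_i$ meets the image, and its preimage has dimension at least $\nu-i$.

The map $f$ is defined over a finite extension $K((u))$ of $K((t))$. The valuations $v_i$ of $z(p_i)$ satisfy $0<v_1<\dots<v_\nu$. On the surface $\Gamma\times\Spec K[[u]]$, blow up the point where the section $z=0$ meets the special fibre, and repeat this with the strict transform of the section, $v_\nu$ times in all. This attaches to $\Gamma$ a chain of rational curves $F_1,\dots,F_{v_\nu}$, where $F_h$ has coordinate $z/u^h$. The section $p_i$ meets $F_{v_i}$ at a point $b_i$ lying on no other component.

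Now blow up further closed points until $f$ extends to a morphism. Let $\Sigma$ be the chain of rational components leading from $\Gamma$ to the strict transform of $F_{v_\nu}$, the latter included. It contains the strict transforms of all $F_h$. Let $T_i$ be the union of the strict transform of $F_{v_i}$ and the preimage of $b_i$. Each $T_i$ is connected, its image in $X$ meets $H_i$, and no two of the $T_i$ share a component.

Consider the exceptional components of the special fibre that are not contracted in $X$. Let $C_1,\dots,C_\ell$ be the images in $Y$ of those on $\Sigma$, in order, and let $C_{\ell+1},\dots,C_{\ell+j}$ be the images of the others. Then (2) holds, since degrees are constant in flat families. For $0<i<\ell$, the part of $\Sigma$ between the $i$-th and the $(i+1)$-st of these components is a node or a contracted subchain. Let $y_i$ be its image in $X$. Define $y_0$ and $y_\ell$ in the same way from the two ends of $\Sigma$; if an end is empty, take any point of $\pi(C_1)$ or $\pi(C_\ell)$ respectively. This gives (1).

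At least $\nu-\ell-j$ of the $T_i$ are contracted in $X$. For each of them, $H_i$ contains one of $y_0,\dots,y_\ell$. Adjoining these points to $k$ thus lowers the transcendence degree of $(H_1,\dots,H_\nu)$ by at least $\nu-\ell-j$, which proves (3).
\end{proof}

\begin{prop}\label{prop:families}
After an extension of $k$, there is a family $V$ through a smooth point of $X$ such that one of the following holds.
\begin{enumerate}
\item[(I)] $\dim V\geq n-1$, and the general member has $\delta\leq n+1$.
\item[(II)] $\dim V\geq n-2$, and the general member has $\delta=\kappa=n$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that no such family exists over any extension of $k$.

Let $\pi\colon Y\to X$ be a projective birational morphism, an isomorphism over $X_\reg$, that dominates the modifications associated with $\cT_X$ and $\cO_X(-mK_X)$. Let $E$ and $B$ be the corresponding quotient bundles on $Y$. For $a\gg0$ the bundle $S^aE\otimes B$ is globally generated, so $B+\frac an\det E$ is nef. Put
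\[
M=(1-\varepsilon)\det E+\eta B,\qquad \eta=\varepsilon/m,
\]
with a rational number $0<\varepsilon\leq\frac12$ so small that $M-(1-\frac1{2n})\det E$ is nef. Then $M$ is nef, it agrees with $-K_X$ over $X_\reg$, and $M\cdot C\geq n-\frac12$ for every rational curve $C$ not contracted by $\pi$. If $\pi(C)$ meets $X_\reg$, then
\[
M\cdot C=\delta+\varepsilon(\kappa-\delta)\geq\delta\geq n,
\]
and $M\cdot C\geq n+\eta$ unless $\delta=\kappa=n$.

A general complete intersection curve lies in $X_\reg$, and $-K_X$ has positive degree on it. Let $g$ be the genus of its normalisation. Composing with powers of Frobenius gives maps $\Gamma\to X_\reg$ from curves of the fixed genus $g$, with arbitrarily large anticanonical degree $d$. By \eqref{eq:def}, such a map lies in a component $W$ of $\Mor(\Gamma,X_\reg)$ of dimension $\nu\geq d+n(1-g)$. Apply Lemma \ref{lem:chain} to $W$, and put
\[
w_i=M\cdot C_i,\qquad\lambda_i=\trdeg_{k(y_{i-1})}k(y_{i-1},y_i).
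\]
For $1\leq i\leq\ell$ we claim the following upper bounds for $\lambda_i+1-w_i$:
\[
\begin{array}{c|cc}
 & y_i\in X_\reg & y_i\in\Sing X\\ \hline
y_{i-1}\in X_\reg & -\eta & -1-\eta\\
y_{i-1}\in\Sing X & 1 & -\frac12
\end{array}
\]
We always have $\lambda_i\leq n$, and $\lambda_i\leq n-2$ if $y_i$ is singular. This gives the second row.

For the first row, work over the algebraic closure of $k(y_{i-1})$. The curve $\pi(C_i)$, with a branch at $y_{i-1}$, is the generic member of a family through $y_{i-1}$. Let $v$ be its dimension. Then $\lambda_i\leq v+1$. If $y_i$ is singular, then even $\lambda_i\leq v$, since each member meets $\Sing X$ in finitely many points. There are three cases.
\begin{itemize}
\item If $\delta=\kappa=n$, then $w_i=n$, and $v\leq n-3$ because (II) fails.
\item In the other cases with $\delta\leq n+1$, we have $w_i\geq n+\eta$, and $v\leq n-2$ because (I) fails.
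\item If $\delta\geq n+2$, then $w_i\geq n+2$.
\end{itemize}
Each case gives both entries of the first row.

Set $\varphi=1+\eta/2$ on $X_\reg$ and $\varphi=0$ on $\Sing X$. The table implies
\[
\lambda_i+1\leq w_i+\varphi(y_i)-\varphi(y_{i-1})-\eta/2\qquad(1\leq i\leq\ell).
\]
Moreover $w_i\geq\frac32$ for $i>\ell$. Lemma \ref{lem:chain} now yields
\[
d+n(1-g)\leq\nu\leq n+\sum_{i=1}^\ell(\lambda_i+1)+j\leq n+2+d-\frac{\eta\ell+j}2.
\]
So $\ell$ and $j$ are bounded independently of $d$. Then $\nu\leq n(\ell+1)+\ell+j$ is bounded too, which is absurd for large $d$.
\end{proof}

\subsection*{The two cases}

\begin{prop}\label{prop:I}
In case {\rm(I)}, $X\simeq\PP^n$.
\end{prop}

\begin{proof}
Let $x$ be the base point of $V$. By Lemmas \ref{lem:complete} and \ref{lem:cone}, $V$ is complete of dimension $n-1$, and the open set $V^\circ$ of members contained in $X_\reg$ is not empty. For $[f]\in V^\circ$ the bundle $f^*\cT_X$ is ample of degree at most $n+1$ and contains $\cT_{\PP^1}$. Hence
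\[
f^*\cT_X\simeq\cO(2)\oplus\cO(1)^{\oplus n-1}.
\]
Any member $C$ contained in $X^\circ$ has $\mu(C)=n+1$, because a limit of general members in $X'$ consists of $C'$ and $\rho$-exceptional curves. By Lemma \ref{lem:meet} such a member belongs to $V^\circ$. Lemma \ref{lem:cone}(3), applied to $X\setminus X^\circ$, shows that $V\setminus V^\circ$ has codimension at least two.

For $[f]\in V^\circ$ the bundle $f^*\cT_X(-1)$ is globally generated and has no $H^1$. So $\cR_x$ is smooth of dimension $n-1$ at $[f]$, and $e$ is \'etale on $q^{-1}(V^\circ)\setminus\sigma$. Thus the finite map $\bar e\colon\bar U\to X$ is \'etale in codimension one. By purity it is \'etale over $X_\reg$, and in particular $o$ is a smooth point of $\bar U$. Lemma \ref{lem:cone}(4) gives $\mathfrak m_o\cO_U=\cO_U(-\sigma)$. The induced map from $U$ to the blow-up of $o$ is birational, and it is finite since $A$ is ample. So it is an isomorphism and $(V,A)\simeq(\PP^{n-1},\cO(1))$. By Lemma \ref{lem:cone}(5), $\bar U\simeq\PP^n$.

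The set $Z=\bar e^{-1}(\Sing X)$ has codimension at least two, so $\PP^n\setminus Z$ is simply connected. Hence $X=\PP^n/G$ for a finite group $G$ acting freely outside $Z$. Local vector fields on $X$ lift to invariant vector fields, first outside $Z$ and then across $Z$. This defines a map $\bar e^*\cT_X\to\cT_{\PP^n}$, which is an isomorphism outside $Z$.

Suppose $1\neq\gamma\in G$, and let $z$ be a fixed point of $\gamma$. A projective transformation that fixes $z$ and acts trivially on $T_z\PP^n$ fixes a hyperplane pointwise. So $(T_z\PP^n)^\gamma$ is a proper subspace, contained in $T_z\Pi$ for some hyperplane $\Pi\ni z$. Choose a line $l\subset\Pi$ through $z$ that is not contained in $Z$. The map
\[
\bar e^*\cT_X|_l\longrightarrow\mathcal N_{\Pi/\PP^n}|_l\simeq\cO_l(1)
\]
is non-zero and vanishes at $z$. Its image is a line bundle of degree at most zero, contradicting ampleness. Hence $G$ is trivial.
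\end{proof}

\begin{prop}\label{prop:II}
In case {\rm(II)}, $\cT_X$ is locally free and $X\simeq\{x_0x_1=x_2^2\}\subset\PP^{n+1}$.
\end{prop}

\begin{proof}
\emph{Step 1: a covering family through a double point.}
Let $C$ be a general member of the given family. By Lemmas \ref{lem:complete} and \ref{lem:cone}(3), $C\subset X^\circ$. By Lemma \ref{lem:codim2}(3), $\cT_X$ is locally free along $C$ and $\mu(C)=n$. The pull-back of $\cT_X$ to $\PP^1$ is $\cO(1)^{\oplus n}$, which does not contain $\cT_{\PP^1}$. So $C$ passes through a singular point $s$. By Lemma \ref{lem:meet}, $-K_{X'}\cdot C'=n$ and $C'$ misses $\Delta$. Hence $s$ is a hypersurface double point.

Parametrise $C'$ by $f'\colon\PP^1\to X'$ with $\rho f'(0)=s$, and let $F$ be an exceptional prime divisor through $f'(0)$. By \eqref{eq:def}, $\Mor(\PP^1,X')$ has dimension at least $2n$ at $[f']$. Sending $0$ into $F$ is one condition. As $\dim\rho(F)\leq n-2$, sending $0$ into the fibre of $F$ over $s$ imposes at most $n-2$ further conditions. Dividing by $\Aut(\PP^1,0)$, we obtain a family through $s$ of dimension at least
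\[
2n-1-(n-2)-2=n-1.
\]
From now on $V$ denotes this family. Its general member lies in the locus where $\cT_X$ is locally free and has $\delta=n$. By Lemma \ref{lem:split}, $V$ is complete of dimension $n-1$, the sheaf $\cT_X$ is locally free, and $\cT_{X_1}\simeq N^{\oplus n}$ on an \'etale Galois cover $X_1$.

The map $e$ lifts to $X_1$, since an \'etale cover of the $\PP^1$-bundle $U$ that is trivial on $\sigma$ is trivial. So $V$ is also a complete family through a double point of $X_1$. If $X_1$ is the asserted quadric, then every automorphism has a fixed point on $\Sing X_1\simeq\PP^{n-2}$, and so $X_1=X$. We may therefore assume $\cT_X\simeq N^{\oplus n}$. Then $-K_X=nN$ and $e^*N\simeq L$.

\emph{Step 2: the family lifts to the blow-up of $s$.}
As $X$ is normal, Riemann--Roch gives
\begin{align*}
\chi(X,jN)&=\frac{N^n}{n!}j^n-\frac{K_X\cdot N^{n-1}}{2(n-1)!}j^{n-1}+O(j^{n-2})\\
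&=N^n\binom jn+\frac{(2n-1)N^n}2\binom j{n-1}+O(j^{n-2}).
\end{align*}
An integer-valued polynomial has integer coefficients in the binomial basis. So $N^n$ is even, and $N^n\geq2$. The projection formula for multiplicities gives
\[
\mult(\mathfrak m_s\cO_{\bar U,o})\leq2\deg\bar e\leq N^n\deg\bar e=L^n=A^{n-1},
\]
and the first inequality is strict unless $\bar e^{-1}(s)=\{o\}$. By Lemma \ref{lem:cone}(4), equality holds throughout and $\mathfrak m_s\cO_U=\cO_U(-\sigma)$.

Let $\tilde X$ be the blow-up of $s$. Its exceptional divisor is a quadric $Q\subset\PP^n$, possibly non-reduced, with $\cO_Q(-Q)=\cO_Q(1)$. We obtain a surjection $\tilde e\colon U\to\tilde X$ with $\tilde e^*Q=\sigma$. It is finite because $A$ is ample. Writing $N$ also for its pull-back, adjunction gives
\begin{equation}\label{eq:K}
K_{\tilde X}=-nN+(n-2)Q=-n(N-Q)-2Q.
\end{equation}

\emph{Step 3: $\tilde e$ is an isomorphism.}
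Let $X^+$ be the normalisation of $\tilde X$, and let $Q^+$ be the pull-back of $Q$. Its support is the image of $\sigma$, hence irreducible. The pull-back of $N-Q$ to $U$ is $q^*A$, which is semiample. Taking norms of sections shows that $N-Q^+$ is semiample on $X^+$. Let $g\colon X^+\to B$ be the associated contraction, so that $B$ is normal and $g_*\cO_{X^+}=\cO_B$. The map $U\to B$ factors as $q$ followed by a finite surjection $h\colon V\to B$. In particular $Q^+\to B$ is finite and surjective.

The generic fibre $\Phi$ of $g$ is a regular projective curve with $H^0(\Phi,\cO_\Phi)=k(B)$, so $\deg K_\Phi\geq-2$. Let $\Theta$ be the conductor divisor on $X^+$. It is effective and supported on $Q^+$. By \eqref{eq:K},
\[
\deg K_\Phi=-2\deg Q^+|_\Phi-\deg\Theta|_\Phi.
\]
It follows that $\Theta=0$, $\deg Q^+|_\Phi=1$ and $\Phi\simeq\PP^1_{k(B)}$. Along $Q$ the variety $\tilde X$ is a hypersurface, so $\Theta=0$ implies that $\tilde X$ is normal. The quadric $Q$ is then integral, and $Q\to B$ is finite and birational, hence an isomorphism.

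The general fibres of $g$, marked by their intersection with $Q$, define a rational map $B\dashrightarrow\cR_s$. Members of $V$ are birational onto their images, so a general fibre of $q$ maps isomorphically onto a fibre of $g$. The natural map $V\to\cR_s$ therefore factors generically through $h$. This natural map is birational onto its image, so $h$ is birational. Thus $\tilde e$ is finite and birational, hence an isomorphism.

Consequently $X=\bar U$ and $(V,A)\simeq(Q,\cO_Q(1))$. Since $H^1(Q,\cO_Q(1))=0$, Lemma \ref{lem:cone}(5) shows that $X$ is the cone over $Q$, a quadric in $\PP^{n+1}$. Its singular locus has dimension $n-2$, because $s\in\Sing X^\circ$. In every characteristic, the normal form of such a quadric is $x_0x_1=x_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charp}]
By Propositions \ref{prop:families}, \ref{prop:I} and \ref{prop:II}, it remains to show that the tangent sheaf of the quadric is not locally free when $p\neq2$. The chart $x_3\neq0$ is then the quotient of $\mathbb A^n$ by the involution changing the signs of two coordinates. If $\cT_X$ were locally free, its pull-back would map isomorphically to $\cT_{\mathbb A^n}$ in codimension one, hence everywhere. But invariant vector fields do not span the tangent space at the origin.
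\end{proof}

\begin{proof}[Proof of the Main Theorem]
Assume that $\cT_X$ is ample. If $n=1$, then $X$ is a smooth curve of genus zero. For $n\geq2$ we apply Theorem \ref{thm:charp} in positive characteristic, and \cite{Sie17} with the Lefschetz principle in characteristic zero.

Conversely, $\cT_{\PP^n}$ is ample. Let $\chr k=2$ and $X=\{x_0x_1=x_2^2\}$. The derivations $\partial/\partial x_2,\dots,\partial/\partial x_{n+1}$ annihilate the equation, so they define a map $\cO_X(1)^{\oplus n}\to\cT_X$. On $X_\reg=\{(x_0,x_1)\neq0\}$ they are independent modulo the Euler field, so the map is an isomorphism there. Both sheaves are reflexive. Hence $\cT_X\simeq\cO_X(1)^{\oplus n}$ is ample.
\end{proof}

\section{Ample subsheaves of the tangent sheaf}

In this section $k=\CC$.

\begin{defn}[generalised cone]
Let $Z$ be a normal projective variety, possibly a point, with an ample line bundle $H$. The \emph{generalised cone} over $(Z,H)$ with vertex $\PP^{r-1}$ is
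\[
X=\Proj\Bigl(\bigoplus_{j\geq0}H^0(Z,H^j)\Bigr)[t_1,\dots,t_r],\qquad\deg t_i=1.
\]
\end{defn}

The sheaf $\cO_X(1)$ is an ample line bundle, and the derivations $\partial/\partial t_i$ define an ample subsheaf $\cO_X(1)^{\oplus r}\subset\cT_X$. The precise form of the Second Theorem is as follows.

\begin{thm}\label{thm:sub}
Let $X$ be a normal complex projective variety of dimension $n$ and $\cE\subset\cT_X$ an ample subsheaf of rank $r\geq1$. Then either $X\simeq\PP^n$ and $\cE=\cT_X$, or $X$ is a generalised cone with vertex $\PP^{r-1}$ and $\cE$ is the subsheaf defined by $\partial/\partial t_1,\dots,\partial/\partial t_r$.
\end{thm}

We need four known results.
\begin{enumerate}
\item[(a)] Vector fields lift to the normalisation \cite{Sei66}. A normal variety with a reduced divisor has a log resolution, an isomorphism where both are smooth, to which all local vector fields tangent to the divisor lift \cite[Section 4]{GKK10}.
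\item[(b)] If a normal projective variety is not uniruled, its cotangent sheaf is nef on a general complete intersection curve of high degree \cite[Corollary 8.6]{Miy87}.
\item[(c)] Let $\mathcal D$ be a non-zero subsheaf of the tangent bundle of a uniruled projective manifold. Suppose that it is an ample bundle on the general member of a minimal covering family of rational curves. Then a dense open subset of the manifold is a projective space bundle, and $\mathcal D$ is tangent to the fibres \cite[Proposition 2.7]{ADK08}.
\item[(d)] An ample subsheaf of $\cT_{\PP^d}$ of rank $r\geq1$ is $\cT_{\PP^d}$ or is isomorphic to $\cO(1)^{\oplus r}$ \cite[Theorem 1.1]{Liu19}.
\end{enumerate}

The next lemma belongs to the circle of results on relative anticanonical bundles in \cite[Theorem 3.1]{ADK08} and \cite[Theorem 5.1]{AD13}. We give a direct proof of the form we need.

\begin{lem}\label{lem:wronski}
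Let $g\colon D\to B$ be a morphism from a projective manifold onto a smooth curve, with general fibre $\PP^d$, $d\geq0$. Put $\cF=\ker(\cT_D\to g^*\cT_B)$. Let $\beta\colon\tilde D\to D$ be a birational morphism of projective manifolds, and let $M\to\beta^*\det\cF$ be a map of line bundles. If both are isomorphisms over the generic point of $B$, then $M$ is not nef and big.
\end{lem}

\begin{proof}
Suppose it is. The bundle $\cG=(g\beta)_*M^a\subset g_*(\det\cF)^a$ has general fibre $H^0(\PP^d,\cO(j))$, where $j=a(d+1)$. Its rank is $O(a^d)$, and $h^0(\cG)$ grows like $a^{d+1}$. Moreover $h^1(\cG)\leq h^1(M^a)=O(a^d)$ by \cite[Theorem 1.4.40]{Laz04}. So $\deg\cG>0$ for $a\gg0$.

Outside a set of codimension two, $\cF$ is a regular foliation. There we have the bundle $\mathcal J$ of $j$-jets of sections of $(\det\cF)^a$ along the leaves. It is filtered with quotients $S^i\cF^\vee\otimes(\det\cF)^a$ for $0\leq i\leq j$. Its determinant is thus the power of $\det\cF$ with exponent $\binom{j+d}d\bigl(a-\frac j{d+1}\bigr)=0$.

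Functions on $B$ are constant along the leaves, so taking jets defines a map $g^*\cG\to\mathcal J$. It is an isomorphism on a general fibre, since a polynomial of degree at most $j$ is determined by its $j$-jet. Its determinant extends to a non-zero section of $g^*(\det\cG)^{-1}$ on $D$. Hence $\deg\cG\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
The case of curves is clear, so let $n\geq2$. Let $\pi\colon Y\to X$ be the modification associated with $\cE$, with quotient bundle $E$.

\emph{Step 1: the leaves.}
By (b), $X$ is uniruled. As in \cite{Sie17}, take a resolution $\hat X$ to which vector fields lift. Let $\mathcal D\subset\cT_{\hat X}$ be the image of the pull-back of $\cE$. It is locally free in codimension one, hence along a general minimal rational curve \cite[II.3.7]{Kol96}, and it is ample on that curve. So (c) applies.

A general fibre $F$ of the resulting bundle is finite over $X$. By (d), the image of $\cE$ in $\cT_F$ is $\cT_F$ or $\cO(1)^{\oplus r}$. In the first case put $P=F$. In the second case the image is given by an $r$-dimensional subspace of $H^0(\cT_F(-1))$, that is, by a linear space $\Lambda\simeq\PP^{r-1}$ in $F$. It is tangent to every $r$-plane $P\supset\Lambda$, and on $P$ it induces $\cT_P(-\log\Lambda)\simeq\cO(1)^{\oplus r}$.

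We obtain a $\PP^r$-bundle $\cP\to T$ with fibres $P_\tau$, and a birational morphism $\cP\to X$. After shrinking $T$, each $P_\tau$ is finite and birational onto its image, and one of the following holds.
\begin{enumerate}
\item[(i)] The pull-back of $\cE$ surjects onto $\cT_{\cP/T}$.
\item[(ii)] It surjects onto $\cT_{\cP/T}(-\log\Lambda)$, for a bundle of hyperplanes $\Lambda_\tau\subset P_\tau$.
\end{enumerate}
These quotients are locally free of rank $r$, so they define a lift $\cP\to Y$. Put $D_\tau=P_\tau$ in case (i) and $D_\tau=\Lambda_\tau$ in case (ii).

\emph{Step 2: the image of $D_\tau$ in $Y$ does not depend on $\tau$.}
Otherwise choose a curve in $T$ along which this image varies, and let $B$ be its smooth projective model. Let $\cP_B$ be the normalisation of the closure in $X\times B$ of the corresponding family of leaves. Over a dense open subset of $B$ it is the pull-back of $\cP$. Local sections of $\cE$, viewed as vector fields on $X\times B$, are tangent to this closure. By (a) they lift to $\cP_B$. In case (ii) they are also tangent to the closure $\Lambda_B$ of the family of hyperplanes. Again by (a), they lift to a resolution $W$ of $\cP_B$, or of $(\cP_B,\Lambda_B)$, that changes nothing over the generic point of $B$.

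Let $D=W$ in case (i), and let $D$ be the strict transform of $\Lambda_B$ in case (ii). Define $\cF$ as in Lemma \ref{lem:wronski}. In case (i) the pull-back $\cE_D$ maps to $\cF$. In case (ii) it maps to the preimage of $\cF$ in the middle term of
\[
0\to\cO_D\to\cT_W(-\log D)|_D\to\cT_D\to0.
\]
In both cases we get a map $\bigwedge^r\cE_D\to\det\cF$. Over the generic point of $B$ it is the quotient defining $\det E$.

Let $\beta\colon\tilde D\to D$ resolve the map $D\dashrightarrow Y$, without changing the generic fibre, and let $M$ be the pull-back of $\det E$ to $\tilde D$. The kernel of $\bigwedge^r\cE_{\tilde D}\to M$ maps to zero in $\beta^*\det\cF$ generically, hence everywhere. So we obtain a map $M\to\beta^*\det\cF$, which is an isomorphism over the generic point of $B$. By the choice of $B$, the map $\tilde D\to Y$ is generically finite onto its image. Thus $M$ is nef and big by Lemma \ref{lem:det}, contradicting Lemma \ref{lem:wronski}.

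\emph{Step 3: the splitting of $\cE$.}
In case (i), Step 2 shows that $P_\tau\to X$ is surjective. It is finite and birational, so $X\simeq\PP^n$ and $\cE=\cT_X$.

In case (ii), choose a point $s\in Y$ in the common image of the $\Lambda_\tau$. A general point of $Y$ is joined to $s$ by the birational image of a line in some $P_\tau$. This curve is not contracted by $\pi$, and $\det E$ has degree $r$ on it. Such curves give a family through $s$ of dimension at least $n-1$. By Lemma \ref{lem:split}, $\cE$ is locally free and becomes $N^{\oplus r}$ on an \'etale Galois cover $X_1$.

\emph{Step 4: the cone.}
We use the method of \cite{Wah83}. The pair $(X_1,N^{\oplus r})$ satisfies the hypotheses of the theorem, and it is in case (ii) because $\cT_{\PP^n}$ does not split. Let $S=\bigoplus_jH^0(X_1,N^j)$. We have $H^1(X_1,N^{-1})=0$ by \cite{Mum67}. So the $r$ given sections of $\cT_{X_1}\otimes N^{-1}$ lift to derivations $\partial_1,\dots,\partial_r$ of $S$ of degree $-1$.

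On a general leaf $P$ the bundle $N$ is $\cO(1)$, so the normalised affine cone over the image of $P$ is $\mathbb A^{r+1}$. By (a) the $\partial_i$ induce vector fields on it. These have degree $-1$, so they are constant, and they are linearly independent. In particular the $\partial_i$ commute, since the leaves cover a dense set.

A non-zero linear combination $\partial$ of the $\partial_i$ thus corresponds to a point of $P$. If $u\in S_j$, $j>0$, does not vanish at that point, then $\partial^ju$ is a non-zero constant. Hence $\partial$ does not vanish on $S_1$. We can therefore choose $t_1,\dots,t_r\in S_1$ with $\partial_it_i=1$ and $\partial_it_j=0$ for $i\neq j$. Taylor's formula gives $S=S'[t_1,\dots,t_r]$, where $S'$ is the common kernel of the $\partial_i$.

The ring $S'\simeq S/(t_1,\dots,t_r)$ is normal. Put $Z=\Proj S'\subset X_1$ and $H=N|_Z$. Then $S'$ agrees with $\bigoplus_{j\geq0}H^0(Z,H^j)$ in large degrees, and so in all degrees by normality. Thus $(X_1,N^{\oplus r})$ has the asserted form.

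Finally, the vertex $\PP^{r-1}$ is exactly the locus where $\Omega^1_{X_1}\to\cE_{X_1}^\vee$ is not surjective. Indeed, its complement is the total space of $H^{\oplus r}$, with relative tangent bundle $\cE_{X_1}$. Along the vertex, $\sum t_i\partial_i$ is non-zero as a section of $\cE_{X_1}$ but vanishes as a vector field. So every deck transformation of $X_1\to X$ preserves the vertex and has a fixed point on it. Hence $X_1=X$.
\end{proof}

\end{document}
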